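# Quantum Semidefinite Programming with SARAH

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known quantum query complexity of a normalized semidefinite program (SDP) with $m$ constraints on $n\times n$ matrices is $\tilde O(\sqrt m/\epsilon^4+\sqrt n/\epsilon^5)$, where $\epsilon$ is the accuracy [4]. We reduce it to $\tilde O(\sqrt m/\epsilon^2+\sqrt n/\epsilon^3)$. The algorithm runs the SARAH recursion [23, 24] on all dyadic time scales, and it draws its samples from stored Gibbs states without consuming them. We also prove that finding a dual solution takes $\Omega(\sqrt m/\epsilon^2)$ block-encoding queries. This determines the complexity, up to logarithmic factors, when $\epsilon^{-2}\le n\le\epsilon^2m$. Whether the second term of the upper bound is optimal remains open.

## 1 Introduction

This paper concerns the *semidefinite* min-max problem

$$\mathrm{val}=\min_{\rho}\max_{j\in[m]}\operatorname{tr}(A_j\rho)=\max_{y}\lambda_{\min}\Big(\sum_{j=1}^m y_jA_j\Big).\tag{1}$$

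Here $m,n\ge2$, the $A_j$ are Hermitian $n\times n$ matrices with $\|A_j\|\le1$, $\rho$ ranges over density matrices, and $y$ ranges over probability vectors.

Every SDP with bounded primal and dual solutions reduces to (1). Quantum algorithms solve it with a square-root dependence on $m$ and $n$, which is optimal [9, 10]. They pay for this with a high power of $1/\epsilon$, and the right power has been open since the first such solvers. We use the standard operator input model.

**Assumption 1 (block-encoding access).** *A query is a use of $U=\sum_j|j\rangle\langle j|\otimes U_j$ or its inverse, possibly controlled, where $U_j$ is a unitary with top-left block $A_j$.*

An *$\epsilon$-accurate primal solution* is a $\rho$ with $\max_j\operatorname{tr}(A_j\rho)\le\mathrm{val}+\epsilon$. We describe it classically, as a mixture of Gibbs states of explicit linear combinations of the $A_j$. An *$\epsilon$-accurate dual solution* is an explicit $y$ with $\lambda_{\min}(\sum_jy_jA_j)\ge\mathrm{val}-\epsilon$. Algorithms must succeed with probability $9/10$, and $\tilde O$ hides powers of $\log(mn/\epsilon)$.

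Our starting point is the analysis of SARAH by Nguyen et al. [24]. SARAH updates an estimator by adding estimates of *differences*, so its error is controlled by the squared movement of the iterates. The descent inequality contains a negative multiple of the same squared movement, and this cancels the error. We apply the argument on every dyadic time scale at once.

Write $\mathcal A\rho=(\operatorname{tr}A_j\rho)_j$ and $\mathcal A^*y=\sum_jy_jA_j$. For $z=(y,\rho)$ and $\omega=(\theta,H)$, with $\theta\in\mathbb R^m$ and $H$ Hermitian, put

$$Jz=(\mathcal A\rho,-\mathcal A^*y),\qquad \Phi(\omega)=\log\sum_je^{\theta_j}+\log\operatorname{tr}e^H .$$

Thus $\nabla\Phi(\omega)$ consists of the Gibbs distribution of $\theta$ and the Gibbs state of $H$. The central update of Algorithm 1 is

$$v^{(l)}=v^{(l+1)}+\mathrm{Diff}(\alpha^{(l)},\alpha^{(l+1)},2^l).\tag{2}$$

The routine $\mathrm{Diff}(\cdot,\cdot,k)$, defined in Section 2.1, estimates a difference of two Gibbs distributions from $\tilde O(k^2)$ samples.

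> **Algorithm 1: Dyadic SARAH**
>
> **Parameters:** $T=2^\ell$ with $\ell\ge1$; $\eta=1/16$; $a_l=2^{-l-1}$ for $0\le l<\ell$, and $a_\ell=2^{-\ell}$.
>
> **Initialize:** $\alpha^{(0)}=\dots=\alpha^{(\ell)}=0$ and $v^{(\ell)}=\mathbf 1/m$.
>
> **Iterate** for $t=1,\dots,T$:
>
> 1. For each $l=\ell-1,\dots,0$ such that $2^l$ divides $t-1$:
>    - if $t>1$, set $\alpha^{(l)}$ to the average of $\omega^+_{t-2^l},\dots,\omega^+_{t-1}$;
>    - compute $v^{(l)}$ by (2).
> 2. Let $\tau_t$ be the matrix part of $\nabla\Phi(\alpha^{(0)})$.
> 3. Set $\omega_t=\sum_la_l\alpha^{(l)}+\eta J(v^{(0)},\tau_t)$ and $z_t=(y_t,\rho_t)=\nabla\Phi(\omega_t)$.
> 4. Set $v_t=v^{(0)}+\mathrm{Diff}(\omega_t,\alpha^{(0)},1)$.
> 5. Set $\omega_t^+=\sum_la_l\alpha^{(l)}+\eta J(v_t,\rho_t)$.
>
> **Result:** $\bar z=(\bar y,\bar\rho)=\frac1T\sum_tz_t$.

We will take $T=\tilde O(1/\epsilon)$. The leading cost of a quantum batch grows like the square root of its size. Level $l$ draws $T/2^l$ batches of size $\tilde O(4^l)$, so all levels have the same leading cost.

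**Related Work:** Brandão and Svore [10] gave the first quantum SDP solver, which was improved in [6]. Brandão et al. [9] separated the dependence on $m$ and $n$ with a fast version of the quantum OR lemma [17]. The best bound we know is that of van Apeldoorn and Gilyén [4]. Their method takes $\tilde O(\epsilon^{-2})$ rounds and consumes $\tilde O(\epsilon^{-2})$ Gibbs states in each. They also prove a lower bound of $\tilde\Omega(\sqrt m/\epsilon)$ for the value. Smaller exponents are known for diagonal matrices, that is, for zero-sum games [5, 7, 14]. A classical sublinear-time solver inspired by the OR lemma appears in [8].

*Table 1: Quantum queries for $s$-sparse matrices, without logarithmic factors.*

| Method | Complexity | Additional assumption |
|---|---|---|
| Brandão–Svore [10] | $s^2\sqrt{mn}\,\mathrm{poly}(1/\epsilon)$ | None |
| van Apeldoorn et al. [6] | $s^2\sqrt{mn}/\epsilon^8$ | None |
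| Brandão et al. [9] | $s^2(\sqrt m/\epsilon^{10}+\sqrt n/\epsilon^{12})$ | None |
| van Apeldoorn–Gilyén [4] | $s(\sqrt m/\epsilon^4+\sqrt n/\epsilon^5)$ | None |
| Bouland et al. [7] | $\sqrt{m+n}/\epsilon^{2.5}+1/\epsilon^3$ | Diagonal matrices |
| **This paper** | $s(\sqrt m/\epsilon^2+\sqrt n/\epsilon^3)$ | **None** |

Three comments apply to Table 1. (a) Under Assumption 1, the bounds of [4] and of this paper hold without the factor $s$. (b) An explicit dual solution costs us a further $\tilde O(s\epsilon^{-7/2})$, which is absorbed when $n\ge1/\epsilon$. (c) Our results count queries and do not bound gates. We address stored quantum registers in superposition, which is a stronger form of memory than [4] requires.

Several ingredients come from earlier work. The outer method is a variant of mirror-prox [22]. Nested snapshots appear in [26], anchoring at an averaged snapshot in [1], and sampling from a difference in [11]. Our correction for Gaussian noise is the penalty method of [12]. Estimating many expectations through one phase is due to [3, 19], Gaussian windows are used in [13], and nondestructive estimation in [18]. The square-root cost of a batch is known for classical weights [7, 14, 16], and the reduction from sampling to counting is that of [20].

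**Contributions:**

- *Convergence.* Dyadic SARAH has expected duality gap $\tilde O(1/T)$, while the square roots of its batch sizes sum to only $\tilde O(T)$ (Theorem 1).
- *Upper bound.* We sample $b$ constraints from reusable Gibbs states with $\tilde O(T\sqrt b)$ further state preparations (Lemma 5). Together with Theorem 1, this improves both terms of [4] by a factor $\epsilon^{-2}$ (Theorem 2 and Corollary 1).
- *Optimality.* We extract dual solutions (Theorem 3) and show that the term $\sqrt m/\epsilon^2$ is necessary for them (Theorem 4).

## 2 Outer Method: Convergence Analysis of Dyadic SARAH

### 2.1 The difference estimator

List the states $\rho_t,\tau_t$ as $\varrho_1,\dots,\varrho_{2T}$. Unrolling Algorithm 1 writes the vector part of each iterate or anchor $\omega$ as

$$\theta=\mathcal A\Big(\sum_ic_i(\omega)\varrho_i\Big),\qquad c(\omega)\in[0,\eta]^{2T}.\tag{3}$$

The coefficients are deterministic. They lie in $[0,\eta]$ because each state enters with weight $\eta$ and is afterwards only averaged.

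Consider a call $\mathrm{Diff}(\omega,\omega',k)$. Let $p,q$ be the Gibbs distributions of $\theta,\theta'$, and put

$$\Delta=\theta-\theta',\qquad \sigma=\|c(\omega)-c(\omega')\|_2/\sqrt T,\qquad h=\|\sqrt p-\sqrt q\|_2 .$$

Let $\Lambda=O(\log n)$ be the factor in Lemma 6(b). The call draws $\lceil128\Lambda\rceil k^2$ triples $j\sim p$, $j'\sim q$, $Y\sim N(\sigma^2/2,\sigma^2)$, all independently. It returns the average of

$$\big(1-e^{-(\Delta_j-\Delta_{j'}+Y)}\big)_+\,(e_j-e_{j'}).\tag{4}$$

This uses no normalizing constants, and it needs $\Delta$ only up to Gaussian noise.

We index the calls by $r$. The output of call $r$ is used in exactly $k_r$ rounds, and

$$\sum_rk_r=(\ell+1)T,\qquad\sum_rk_r^2\le2T^2.\tag{5}$$

Let $D$ be the sum of the classical and quantum relative entropies of two pairs. Write $\alpha_t^{(l)}$ for the anchors in round $t$, and $w_t^{(l)}=\nabla\Phi(\alpha^{(l)}_t)$. The *movement* is

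$$M=\sum_{t=1}^T\sum_{l=0}^\ell a_lD(z_t\|w_t^{(l)}).$$

**Lemma 1.** *In Algorithm 1, $\sum_rh_r^2\le12M$ and $\sum_r\sigma_r^2\le1$.*

**Lemma 2.** *Given the past, the output $d$ of a call satisfies $\|d\|_1\le2$, $\mathbb E d=p-q$, and*

$$\mathbb E\|\mathcal A^*(d-p+q)\|^2\le(h^2+\sigma^2)/k^2 .$$

### 2.2 Convergence

Define $\mathrm{gap}(y,\rho)=\max_j\operatorname{tr}(A_j\rho)-\lambda_{\min}(\mathcal A^*y)$. The two lemmas bound the estimation error in terms of $M$, and the anchors put $-M$ into the descent inequality. This gives the following result.

**Theorem 1 (Convergence).** *Let $L=(\ell+2)\log(mn)$. Algorithm 1 satisfies*

$$\mathbb E\,\mathrm{gap}(\bar z)\le\frac{16L}{T},\qquad\mathbb E\sum_rh_r^2\le48L .$$

**Remark 1.** A fresh batch of $T$ samples in every round, as in [14], makes the square roots of the batch sizes sum to $T^{3/2}$. The recursion (2) saves a factor $\sqrt T$ in both terms of our final bound.

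## 3 Quantum Implementation: Sampling from Reusable Gibbs States

### 3.1 The sampler

Each quantum subroutine below has an error parameter $\delta$, which enters its cost polylogarithmically. The subroutines are used $\mathrm{poly}(m,n,T)$ times. A small enough inverse-polynomial $\delta$ therefore changes the final output law by at most $1/100$ in total variation. We state the lemmas as if they were exact, with this understanding.

By Lemma 2, every matrix part in Algorithm 1 is $\mathcal A^*u$ for a known $u$ with $\|u\|_1\le\eta(2\ell+3)T$. By Lemma 7(d), a unitary $G_i$ making $\tilde O(\sqrt nT)$ queries prepares a purification $\psi_i$ of $\varrho_i$. A *preparation* is one use of $G_i^{\pm1}$, possibly controlled on $i$. All other queries are called *direct*.

As soon as $\varrho_i$ is defined, we store $K=\tilde O(T)$ copies of $\psi_i$. Let $\Psi$ be the product of all stored copies. A vector $\theta=\mathcal A(\sum_ic_i\varrho_i)$ is *admissible* if $c$ is known, involves only stored states, and has $\|c\|_\infty\le1$. By (3), every vector passed to Diff is admissible.

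**Lemma 3.** *Suppose we have one copy of a state $\phi$, controlled reflections about $\phi$, and a controlled block-encoding of Hermitian contractions $B_1,\dots,B_b$. For $\sigma\in(0,1]$, we can output independent samples from $N(\langle\phi|B_r|\phi\rangle,\sigma^2)$, $r\in[b]$, and keep $\phi$. This takes $\tilde O(\sqrt b/\sigma)$ reflections and $\tilde O(b/\sigma)$ uses of the block-encoding. The bounds do not depend on the dimension.*

The last sentence matters, because the logarithm of the dimension of $\Psi$ grows polynomially with $T$.

**Lemma 4.** *Let $\theta^1,\dots,\theta^b$ be admissible, with coefficient vectors $c^1,\dots,c^b$.*

*(a) Suppose $|c^r_i|\le\beta\pi_i$ for a probability vector $\pi$, and let $0<\sigma\le\beta$. Given indices $j_r$, we can sample from $N(\theta^r_{j_r},\sigma^2)$ for all $r$, with $\tilde O(b\beta/\sigma)$ direct queries and $\tilde O(\sqrt b\beta/\sigma)$ preparations.*

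*(b) Given nonempty sets $S_r\subseteq[m]$ of size at most $g$, we can estimate every $\log\sum_{j\in S_r}e^{\theta^r_j}$ within $\zeta=1/(1+\lceil\log_2m\rceil)$, with $\tilde O(bT\sqrt g)$ direct queries and $\tilde O(T\sqrt b)$ preparations.*

*In both cases $\Psi$ is kept, the $b$ outputs are independent, and the law of each depends only on its own request.*

**Lemma 5.** *Given $N$ admissible vectors, we can draw $b$ samples from the Gibbs distribution of each, all independently, and keep $\Psi$. This takes $\tilde O(NT(\sqrt{mb}+b))$ direct queries and $\tilde O(T\sqrt{Nb})$ preparations.*

### 3.2 Total complexity

Consider a call with parameter $k$. If $\sigma=0$, its output is zero. Otherwise Lemma 5 supplies the $\tilde O(k^2)$ pairs $(j,j')$. Put $c=c(\omega)-c(\omega')$ and apply Lemma 4(a) with $\beta=\|c\|_1$ and $\pi=|c|/\beta$. It supplies each $\Delta_j$ and $\Delta_{j'}$ with noise variance $\sigma^2/2$. Subtracting these and adding $\sigma^2/2$ gives the exponent in (4).

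Since $\beta/\sigma\le\sqrt2T$, the call costs $\tilde O(T(k\sqrt m+k^2))$ direct queries and $\tilde O(Tk)$ preparations. By (5), the whole run, including the construction of $\Psi$, costs

$$\tilde O(\sqrt mT^2+T^3)\ \text{direct queries}\qquad\text{and}\qquad\tilde O(T^2)\ \text{preparations}.$$

Finally, apply Lemma 4(b) to $\theta=T\mathcal A\bar\rho$ and $S=[m]$, and divide by $T$. This gives $\max_j\operatorname{tr}(A_j\bar\rho)$ within $(1+\log m)/T$.

Let $T$ be the least power of two with $T\ge CL/\epsilon$, for a large constant $C$. Theorem 1 and Markov's inequality then give the main theorem.

**Theorem 2 (Value and primal solution).** *Suppose that Assumption 1 holds and $\epsilon\in(0,1)$. A quantum algorithm finds $\mathrm{val}$ within $\epsilon$, and an $\epsilon$-accurate primal solution, with*

$$\tilde O\Big(\frac{\sqrt m}{\epsilon^2}+\frac{\sqrt n}{\epsilon^3}\Big)\ \text{queries}.$$

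**Corollary 1 (Standard form).** *Consider a feasible SDP*

$$\mathrm{OPT}=\max\{\operatorname{tr}(A_0X):\ X\succeq0,\ \operatorname{tr}(A_jX)\le b_j\text{ for }j\in[m]\}.$$

*Assume $\|A_j\|\le1$, $A_1=I$, $b_1=R\ge1$ and $|b_j|\le R$. Assume the dual attains $\mathrm{OPT}$ at a point of $\ell_1$-norm at most $R'$, where $R'\ge1$. Put $\gamma=RR'/\epsilon$. Then $\mathrm{OPT}$ can be found within $\epsilon$ with $\tilde O(\sqrt m\gamma^2+\sqrt n\gamma^3)$ queries. With sparse access to $s$-sparse matrices, the bound is multiplied by $s$.*

### 3.3 Dual solutions and a lower bound

The estimators $v_t$ can have negative entries, so their average need not be a dual solution. We use the second bound of Theorem 1 to find $\tilde O(T^2)$ constraints that nearly preserve the value, and then solve the smaller problem.

**Theorem 3 (Dual solution).** *Under Assumption 1, an $\epsilon$-accurate dual solution can be found with $\tilde O(\sqrt m/\epsilon^2+\sqrt n/\epsilon^3+\epsilon^{-7/2})$ queries.*

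**Theorem 4 (Lower bound).** *There is a constant $\epsilon_0>0$ such that, for $\epsilon\le\epsilon_0$ and $m,n\ge\epsilon^{-2}$, finding an $\epsilon$-accurate dual solution under Assumption 1 takes $\Omega(\sqrt m/\epsilon^2)$ queries.*

**Corollary 2.** *For $\epsilon\le\epsilon_0$ and $\epsilon^{-2}\le n\le\epsilon^2m$, the query complexity of finding $\epsilon$-accurate primal and dual solutions of (1) is $\tilde\Theta(\sqrt m/\epsilon^2)$.*

**Remark 2.** Two questions remain open. We do not know whether $\sqrt n/\epsilon^3$ is necessary when $n>\epsilon^2m$. Also, Theorem 4 does not apply to algorithms that output only the value.

# Appendix

## Useful Existing Results

We use the pairing $\langle(\theta,H),(y,\rho)\rangle=\theta^{\mathsf T}y+\operatorname{tr}H\rho$. The norms are $\|z\|_1=\|y\|_1+\|\rho\|_{\rm tr}$ and $\|\omega\|_\infty=\max(\|\theta\|_\infty,\|H\|)$. Then $\|Jz\|_\infty\le\|z\|_1$, $\langle Jz,z\rangle=0$, and $\mathrm{gap}(z)=\max_u\langle Jz,u\rangle$ over feasible pairs $u$. Let $\mathrm{Ent}(u)\ge0$ be the total entropy of $u$.

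**Lemma 6.** *(a) (Gibbs variational principle and Pinsker's inequality.) For feasible $u,z$ and all $\omega,\xi$,*

$$D(u\|\nabla\Phi(\omega))=\Phi(\omega)-\langle\omega,u\rangle-\mathrm{Ent}(u),\tag{6}$$

$$\|u-z\|_1^2\le4D(u\|z),\qquad\Phi(\omega+\xi)\le\Phi(\omega)+\langle\xi,\nabla\Phi(\omega)\rangle+\|\xi\|_\infty^2.\tag{7}$$

*For probability vectors, $\|\sqrt p-\sqrt q\|_2^2\le\mathrm{KL}(p\|q)$.*

*(b) (Matrix Khintchine inequality with symmetrization [25].) There is $\Lambda=O(\log n)$ such that independent mean-zero Hermitian matrices of size at most $n+1$ satisfy $\mathbb E\|\sum_iX_i\|^2\le\Lambda\sum_i\mathbb E\|X_i\|^2$.*

A circuit with fresh ancillas has *acceptance operator* $F$ if it accepts each input $\phi$ with probability $\langle\phi|F|\phi\rangle$. One use of the circuit and one of its inverse block-encode $F$.

**Lemma 7.** *The following hold up to error $\delta$, with powers of $\log(1/\delta)$ hidden.*

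*(a) [15] A product of block-encoded matrices is block-encoded with one use of each factor. A linear combination with coefficients of $\ell_1$-norm at most one takes one use of the controlled family.*

*(b) [15] For a block-encoded Hermitian $B$, the unitary $e^{\mathrm itB}$ takes $\tilde O(1+|t|)$ uses. Hence phase estimation within $\kappa$ takes $\tilde O(1/\kappa)$ uses. For $C>0$, $\tilde O(1+C)$ uses block-encode $P(B)$, where $P$ is a real polynomial with $|P|\le1$ on $[-1,1]$ and $|P(x)-Cx|\le\delta$ for $|x|\le1/(2C)$.*

*(c) [15, 21] Given a circuit with acceptance operator $F$ and $0\le a<a'\le1$, $\tilde O(1/(\sqrt{a'}-\sqrt a))$ uses of it and its inverse give a circuit with acceptance operator $\chi(F)$. Here $\chi\le\delta$ on $[0,a]$ and $\chi\ge1-\delta$ on $[a',1]$.*

*(d) [4, 6] Given a block-encoding of an $n\times n$ Hermitian matrix $H/\beta$, $\beta\ge1$, a unitary circuit with $\tilde O(\sqrt n\beta)$ uses prepares a purification of $e^H/\operatorname{tr}e^H$. (All measurements in the Gibbs sampler are deferred.)*

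Several circuits can be run under the control of an index register. After padding, this costs as many queries as the longest of them.

## Dyadic SARAH

### Proof of Lemma 1

Let $\mathrm{dist}$ be any pseudometric on the iterates and anchors, and put $M_l=a_l\sum_t\mathrm{dist}(\omega_t,\alpha_t^{(l)})^2$. Sum the squared distance between the two arguments over the calls of level $l<\ell$. By the triangle inequality, the sum is

$$2^{-l}\sum_t\mathrm{dist}(\alpha_t^{(l)},\alpha_t^{(l+1)})^2\le2^{1-l}\Big(\frac{M_l}{a_l}+\frac{M_{l+1}}{a_{l+1}}\Big)\le4M_l+8M_{l+1}.$$

The calls in step 4 contribute $2M_0$. The sum over all calls is therefore at most $12\sum_lM_l$. Taking $\mathrm{dist}$ to be the distance $h$ and using Lemma 6(a) proves the first claim.

For the second claim, take the Euclidean distance between coefficient vectors. Put $c_t=c(\omega_t^+)$, $c_t^{(l)}=c(\alpha_t^{(l)})$ and $\hat c_t=\sum_la_lc_t^{(l)}$. Both $c_t$ and $c(\omega_t)$ equal $\hat c_t$ plus $\eta$ in a coordinate where all current anchors vanish. Since $\sum_la_l=1$,

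$$\sum_la_l\|c(\omega_t)-c_t^{(l)}\|_2^2=\eta^2+\sum_la_l\|c_t^{(l)}\|_2^2-\|\hat c_t\|_2^2=2\eta^2+\sum_la_l\|c_t^{(l)}\|_2^2-\|c_t\|_2^2 .$$

Each anchor is zero or an average over the preceding block, so convexity gives $\sum_t\|c_t^{(l)}\|_2^2\le\sum_t\|c_t\|_2^2$. Thus $\sum_lM_l\le2\eta^2T$, and $\sum_r\sigma_r^2\le24\eta^2\le1$. ∎

### Proof of Lemma 2

If $\sigma=0$, then $p=q$ and $d=0$. Otherwise $0<\sigma\le1$ by Lemma 1. Let $W\in[0,1]$ be the scalar weight in (4). Clearly $\|d\|_1\le2$.

Put $x=\Delta_j-\Delta_{j'}$, so that $e^{-x}=p_{j'}q_j/(p_jq_{j'})$. The density $\varphi$ of $Y$ satisfies $\varphi(-t)=e^{-t}\varphi(t)$. Hence

$$p_jq_{j'}\,\mathbb E[1-W\mid j,j']=\int\min\{p_jq_{j'}\varphi(t),\ p_{j'}q_j\varphi(-t)\}\,dt .$$

The right side is symmetric in $j$ and $j'$, so $\mathbb E(1-W)(e_j-e_{j'})=0$. This gives $\mathbb Ed=\mathbb E(e_j-e_{j'})=p-q$.

The function $f(x)=(1-e^{-x})_+$ is 1-Lipschitz and is at most $2(1-e^{-x/2})_+$. Since $\sum_j\sqrt{p_jq_j}=1-h^2/2$,

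$$\mathbb Ef(x)^2\le4\sum_{j,j'}\big(\sqrt{p_jq_{j'}}-\sqrt{p_{j'}q_j}\big)_+^2=4\big(1-(1-h^2/2)^2\big)\le4h^2 .$$

From $W\le f(x)+|Y|$ we get $\mathbb EW^2\le8h^2+3\sigma^2$. For $X=W(A_j-A_{j'})$ it follows that

$$\mathbb E\|X-\mathbb EX\|^2\le4\,\mathbb E\|X\|^2\le128(h^2+\sigma^2).$$

Lemma 6(b) completes the proof. ∎

### Proof of Theorem 1

*Descent inequality.* Put $g_t=J(v_t,\rho_t)$, $g_t'=J(v^{(0)},\tau_t)$ and $z_t^+=\nabla\Phi(\omega_t^+)$. By (6) and step 5, every feasible $u$ satisfies

$$\eta\langle g_t,u-z_t\rangle=\sum_la_l\big[D(u\|w_t^{(l)})-D(z_t\|w_t^{(l)})\big]-D(u\|z_t^+)+D(z_t\|z_t^+).$$

By (6) and (7), the last term is at most $\eta^2\|g_t-g_t'\|_\infty^2$. The expression (6) is convex in $\omega$, and it is at most $\log(mn)$ at $\omega=0$. Hence

$$\sum_tD(u\|w_t^{(l)})\le2^l\log(mn)+\sum_tD(u\|z_t^+).$$

Since $\sum_la_l2^l=\ell/2+1$, summing over $t$ gives

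$$\eta\sum_t\langle g_t,u-z_t\rangle\le(\ell/2+1)\log(mn)-M+\eta^2\sum_t\|g_t-g_t'\|_\infty^2.\tag{8}$$

*Estimation errors.* Let $\xi_r=(0,-\mathcal A^*(d_r-p_r+q_r))$, and let $I_r$ be the set of $k_r$ rounds that use call $r$. In the order of the calls, the $\xi_r$ are martingale differences. The recursion (2) telescopes to

$$g_t=Jz_t+\sum_{r:\,t\in I_r}\xi_r .$$

Let $V_1$ and $V_4$ be the sums of $k_r^2\,\mathbb E\|\xi_r\|_\infty^2$ over the calls in steps 1 and 4, respectively. Lemmas 1 and 2 give

$$V:=V_1+V_4\le12\,\mathbb EM+1.\tag{9}$$

Now maximize over $u$. We find that $\eta T\,\mathrm{gap}(\bar z)$ is at most the right side of (8) plus

$$\max_u\Big\langle-\eta\sum_rk_r\xi_r,\,u\Big\rangle+\eta\sum_r\sum_{t\in I_r}\langle\xi_r,z_t\rangle.\tag{10}$$

The first term of (10) is at most $\Phi(-\eta\sum_rk_r\xi_r)$. Applying (7) one call at a time bounds its expectation by $\log(mn)+\eta^2V$.

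In the second term, a call in step 4 contributes zero in expectation, since $z_t$ is fixed before that call. For a call of level $l$, the point $w_t^{(l)}$ is fixed before the call and is constant on $I_r$. We may therefore replace $z_t$ by $z_t-w_t^{(l)}$. By (7) and $1/a_l=2k_r$,

$$\eta\langle\xi_r,z_t-w_t^{(l)}\rangle\le\frac{a_l}4D(z_t\|w_t^{(l)})+8\eta^2k_r\|\xi_r\|_\infty^2 .$$

So the second term has expectation at most $\mathbb EM/4+8\eta^2V_1$.

Finally, $g_t-g_t'=J(z_t-w_t^{(0)})+\xi_r$, where $r$ is the call in step 4. Thus $\mathbb E\sum_t\|g_t-g'_t\|_\infty^2\le16\,\mathbb EM+2V_4$.

*Cancellation.* The iterates are bounded, so $\mathbb EM$ is finite. Combining the bounds above with (9),

$$\eta T\,\mathbb E\,\mathrm{gap}(\bar z)\le(\ell/2+2)\log(mn)+9\eta^2-\big(\tfrac34-124\eta^2\big)\mathbb EM\le L-\tfrac14\mathbb EM .$$

Both the gap and $M$ are nonnegative. Hence $\mathbb E\,\mathrm{gap}(\bar z)\le16L/T$ and $\mathbb EM\le4L$. Lemma 1 then gives $\mathbb E\sum_rh_r^2\le48L$. ∎

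## Quantum Implementation

### Proof of Lemma 3

Put $\mu_r=\langle\phi|B_r|\phi\rangle$. We may assume that $\sigma$ is at most a small multiple of $\log^{-1/2}(b/\delta)$, since further noise can be added classically.

Prepare $b$ integer registers, each with amplitudes proportional to $e^{-\sigma^2\xi^2}$ on $|\xi|\le X=\tilde O(1/\sigma)$. Suppose we apply the phase $\exp(\mathrm i\sum_r\xi_r\mu_r)$ and measure each register in a Fourier basis with a uniformly random offset. The outcomes $x_r\in[-\pi,\pi)$ are independent. Up to the truncation error, Poisson summation shows that $x_r$ has density proportional to

$$\Big(\sum_{k\in\mathbb Z}e^{-(x-\mu_r+2\pi k)^2/(4\sigma^2)}\Big)^2 .$$

Since $|\mu_r|\le1$, this law is within $\delta/b$ of $N(\mu_r,\sigma^2)$.

It remains to apply the phase. Put $B_\xi=\sum_r\xi_rB_r$. Controlled on $\xi$, one use block-encodes $B_\xi/(bX)$. Under the squared amplitudes, the $\xi_r$ are independent and symmetric, so all their mixed moments are nonnegative. Expanding the power and using $\|B_r\|\le1$ gives

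$$\|\mathbb EB_\xi^{2k}\|\le\mathbb E\Big(\sum_r\xi_r\Big)^{2k}\le(2kbX^2)^k .$$

Put $Y=eX\sqrt{2kb}$. By Markov's inequality, the expected weight of $\phi$ on eigenvalues of $B_\xi$ outside $[-Y,Y]$ is at most $e^{-2k}$.

Apply Lemma 7(b) with $C=bX/(2Y)$. It block-encodes a Hermitian $B'_\xi$ with

$$\mathbb E\Big|\langle\phi|B'_\xi|\phi\rangle-\frac1{2Y}\sum_r\xi_r\mu_r\Big|\le\delta+(1+C)e^{-2k}=:\delta'.$$

One controlled reflection block-encodes $\Pi=|\phi\rangle\langle\phi|$. The state $\phi$ is an eigenvector of $\Pi B'_\xi\Pi$, with eigenvalue $\langle\phi|B'_\xi|\phi\rangle$. Simulating this Hamiltonian for time $2Y$ therefore keeps $\phi$ and applies the desired phase, with squared error at most $4Y\delta'$. A logarithmic $k$ makes this error negligible.

The cost is $\tilde O(Y)=\tilde O(\sqrt b/\sigma)$ reflections and $\tilde O(Y(1+C))=\tilde O(b/\sigma)$ uses. ∎

### Proof of Lemma 4

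**(a)** Apply Lemma 3, with standard deviation $\sigma/\beta$, to

$$\phi=\sum_i\sqrt{\pi_i}\,|i\rangle\psi_i,\qquad B_r=\sum_{i:\,\pi_i>0}\frac{c_i^r}{\beta\pi_i}|i\rangle\langle i|\otimes A_{j_r}.$$

Here $\langle\phi|B_r|\phi\rangle=\theta^r_{j_r}/\beta$. Creating $\phi$, or reflecting about it, takes $O(1)$ preparations. The stored state $\Psi$ is not touched.

**(b)** *Reflection about $\Psi$.* The state $\Psi$ has $K'\le2TK$ factors. Choose one uniformly, undo its preparation, and accept if the result is not $|0\rangle$. The acceptance operator is an average of $K'$ commuting projectors. Its kernel is spanned by $\Psi$, and its other eigenvalues are at least $1/K'$. Amplify by Lemma 7(c), flip the phase on acceptance, and uncompute. This reflects about $\Psi$ with $\tilde O(\sqrt{K'})=\tilde O(T)$ preparations.

*A threshold test.* Fix an admissible $\theta$, a set $S$ and a number $\lambda$. Put $\kappa=\zeta/50$ and $Z=\sum_{j\in S}e^{\theta_j}$. Define

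$$\Theta_j=\frac1K\sum_i\sum_{k=1}^Kc_iA_j^{(i,k)},$$

where $A_j^{(i,k)}$ acts on the $k$-th copy of $\psi_i$. One query block-encodes $\Theta_j/(2T)$.

The summands act on different factors of a product state. So the spectral measure of $\Theta_j$ in $\Psi$ is the law of a sum of independent variables, with mean $\theta_j$. By Hoeffding's inequality, its mass outside $\theta_j\pm\kappa$ is at most $2e^{-\kappa^2K/(4T)}$. We choose $K=\tilde O(T)$ to make this at most $\delta^2$.

Estimate the eigenvalue of $\Theta_j$ within $\kappa$, obtaining $x$, and accept with probability $\min(1,e^{x-\lambda}/2)$. This takes $\tilde O(T)$ queries, and its acceptance operator $F_j$ is a function of $\Theta_j$. With $f_j=\min(1,e^{\theta_j-\lambda}/2)$, we have

$$\|(F_j-f_j)\Psi\|\le(e^{2\kappa}-1)f_j+2\delta\le3\kappa f_j+2\delta .$$

Put $F=\sum_{j\in S}F_j$ and $f=\sum_{j\in S}f_j$, and take $2m\delta\le\kappa$. The $F_j$ need not commute, but the triangle inequality still gives $\|(F-f)\Psi\|\le3\kappa f+\kappa$. By Chebyshev's inequality, the spectral measure of $F$ in $\Psi$ has mass at least $3/4$ within $6\kappa f+2\kappa$ of $f$. There are two cases of interest.

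- If $\log Z\le\lambda$, then $f\le1/2$, and this mass lies at or below $1/2+5\kappa$.
- If $\log Z\ge\lambda+40\kappa$, then $f\ge1/2+20\kappa$, and this mass lies at or above $1/2+10\kappa$.

Choosing $j\in S$ uniformly gives a circuit with acceptance operator $F/|S|$. Lemma 7(c) separates the two ranges with $\tilde O(\sqrt g/\kappa)$ uses. We obtain a test that makes $\tilde O(T\sqrt g)$ direct queries. It accepts $\Psi$ with probability at most $1/3$ in the first case, and at least $2/3$ in the second.

*Running all tests together.* Measuring these tests could damage $\Psi$. We instead apply Lemma 3 to their $b$ acceptance operators, with $\phi=\Psi$. An inverse-polylogarithmic standard deviation keeps all errors below $1/7$, so comparing each output with $1/2$ separates the two cases. This costs $\tilde O(bT\sqrt g)$ direct queries and $\tilde O(T\sqrt b)$ preparations.

Since $\log Z\in[-2T,2T+\log m]$, logarithmically many rounds of simultaneous bisection on $\lambda$ locate every $\log Z$ within $50\kappa=\zeta$. Each bisection sees only its own acceptance probabilities plus independent Gaussian noise. This proves the independence claim. ∎

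### Proof of Lemma 5

First let $N=1$. Write $y$ for the Gibbs distribution and $Z_S=\sum_{j\in S}e^{\theta_j}$. Split $[m]$ into at most $b$ groups of size at most $g=\lceil m/b\rceil$, and put a balanced binary tree on each group. Use Lemma 4(b) to estimate $Z_S$ for all groups, and let $\hat Z$ be the sum of the estimates.

Launch $\tilde O(b)$ walkers. Each picks a group with probability proportional to its estimate, and then descends the tree. At every node it obtains its own fresh estimates for the two children and picks a child proportionally. All requests at one depth form a single call to Lemma 4(b).

A walker makes at most $1/\zeta$ choices. Each probability it uses is within a factor $e^{2\zeta}$ of the exact conditional probability. If it reaches leaf $j$, the product $P$ of these probabilities therefore satisfies $e^{-2}\le P/y_j\le e^2$.

By Lemma 4(a), with uniform $\pi$ and $\beta=2T$, each walker obtains $x\sim N(\theta_j,\sigma^2)$. An inverse-polylogarithmic $\sigma$ ensures $|x-\theta_j|\le1$ except with negligible probability. The walker is accepted with probability

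$$\frac{e^{x-4}}{P\hat Z}\in[e^{-8},1].$$

Given the group estimates, the walkers are independent and identically distributed. Regard a walker's estimates at all nodes as drawn in advance. It then reaches $j$ with probability $P$, which cancels the denominator above. So it reaches $j$ and is accepted with probability $e^{\theta_j+\sigma^2/2-4}/\hat Z$, which is proportional to $y_j$. Except with negligible probability, at least $b$ walkers are accepted, and we output the first $b$.

There are $O(\log m)$ calls to Lemma 4, and $b\sqrt g\le\sqrt{mb}+b$. This gives the stated costs. For general $N$, merge the calls made for the $N$ vectors into batches of size $\tilde O(Nb)$. ∎

### Proof of Corollary 1

For $\lambda\in[-R,R]$, consider (1) in dimension $n+1$ with the matrices

$$(\lambda/R)I-(A_0\oplus0),\qquad(A_j\oplus0)-(b_j/R)I\quad(j\in[m]).$$

After scaling by a constant, they are block-encoded with $O(1)$ queries. With sparse access, $O(1)$ queries block-encode $A_j/s$ [15], so $\tilde O(s)$ queries block-encode $A_j/2$ by Lemma 7(b).

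Let $v(\lambda)$ be the value of this problem. If $\lambda\le\mathrm{OPT}$, then $v(\lambda)\le0$. Conversely, let $X$ be $R$ times the leading $n\times n$ block of an optimal $\rho$, and let $y^*$ be the dual optimum of the SDP. Then

$$\lambda\le\operatorname{tr}(A_0X)+Rv(\lambda)\le\sum_jy_j^*\operatorname{tr}(A_jX)+Rv(\lambda)\le\mathrm{OPT}+2RR'\,v(\lambda)_+ .$$

Estimate $v(\lambda)$ within $1/(8\gamma)$ by Theorem 2, taking medians to reduce the failure probability. An estimate above $1/(8\gamma)$ implies $\lambda>\mathrm{OPT}$. Any other estimate implies $\lambda\le\mathrm{OPT}+\epsilon/2$. Bisection on $\lambda$ completes the proof. ∎

## Dual Solutions

### Proof of Theorem 3

*Finding a support.* Run Algorithm 1. Add a formal call $r=0$, used in all rounds, with $p_0=\mathbf 1/m$, $q_0=0$, $k_0=T$ and $h_0=1$. For every call, draw $b_r=\lceil4\Lambda(\ell+2)^2\rceil k_r^2$ new samples from $p_r$. Let $S$ be the set of all sampled indices. By (5) and Lemma 5, $|S|=\tilde O(T^2)$, and the cost stays within the bound of Theorem 2.

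Let $\mathrm{val}_S$ be the value of (1) restricted to $S$. We show that it is close to $\mathrm{val}$. Coordinatewise,

$$\sqrt{y_t}\le\sum_{r:\,t\in I_r}(\sqrt{p_r}-\sqrt{q_r})_+ ,$$

and the sum has $\ell+2$ terms. Square by Cauchy–Schwarz and average over $t$. This shows that $\bar y=\sum_r\nu_r$ for some vectors with

$$0\le\nu_r\le\frac{(\ell+2)k_r}T(\sqrt{p_r}-\sqrt{q_r})_+^2 .$$

For the analysis only, define

$$\tilde y=\sum_r\frac1{b_r}\sum_{j\text{ in batch }r}\frac{\nu_r(j)}{p_r(j)}\,e_j,\qquad \mathrm{err}=\Big\|\sum_j(\tilde y_j-\bar y_j)(A_j\oplus1)\Big\| .$$

The vector $\tilde y$ is nonnegative, is supported on $S$, and has conditional mean $\bar y$. Since $(\sqrt p-\sqrt q)_+^2\le p$, the weight $\nu_r(j)/p_r(j)$ has second moment at most $(\ell+2)^2k_r^2h_r^2/T^2$. Lemma 6(b) and Theorem 1 give

$$\mathbb E\,\mathrm{err}^2\le T^{-2}\,\mathbb E\sum_{r\ge0}h_r^2\le49L/T^2 .$$

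The quantity $\mathrm{err}$ bounds both $\|\mathcal A^*(\tilde y-\bar y)\|$ and $|\|\tilde y\|_1-1|$. Normalizing $\tilde y$ gives $\mathrm{val}_S\ge\lambda_{\min}(\mathcal A^*\bar y)-2\,\mathrm{err}$. This also holds if $\tilde y=0$, since then $\mathrm{err}\ge1$. Therefore $\mathbb E[\mathrm{val}-\mathrm{val}_S]\le30L/T$.

*Solving on the support.* Run Algorithm 1 again on the constraints in $S$, with iterates $y'_t$ and average $\bar y'$. Use Lemma 5 with $N=b=T$ to draw $T$ samples from each $y'_t$. Output the empirical distribution $\hat y$ of all these samples.

By Lemma 6(b), $\mathbb E\|\mathcal A^*(\hat y-\bar y')\|\le2\sqrt\Lambda/T$. With Theorem 1, this shows that the nonnegative quantity $\mathrm{val}-\lambda_{\min}(\mathcal A^*\hat y)$ has expectation $O(L/T)$. Markov's inequality gives the required accuracy.

The last sampling step takes $\tilde O(T^2)$ preparations and $\tilde O(T^2(\sqrt{|S|T}+T))=\tilde O(T^{7/2})$ direct queries. ∎

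### Proof of Theorem 4

*The instance.* Let $c$ be a small constant and $\epsilon_0=\sqrt c$. Put $k=\lfloor c/\epsilon^2\rfloor$, $g=\lfloor m/k\rfloor\ge2$ and $\beta=k^{-1/2}$. Let $e_0,\dots,e_k$ be orthonormal in $\mathbb C^n$. For a hidden $x\in[g]^k$, define

$$A_{a,i}=\tfrac12\big(e_0e_a^*+e_ae_0^*+\beta\,\mathbf 1[i=x_a]\,I\big),\qquad a\in[k],\ i\in[g].$$

Call $(a,x_a)$ *marked*. Any remaining constraints are unmarked members of group $a=1$.

Block-encode the scalar $t\in\{0,\beta\}$ by $\left(\begin{smallmatrix}t&\sqrt{1-t^2}\\\sqrt{1-t^2}&-t\end{smallmatrix}\right)$, and combine it with a fixed block-encoding of $e_0e_a^*+e_ae_0^*$. The marked and unmarked versions of $U_{a,i}$ then differ by at most $2\beta$ in norm.

*A solution reveals most of $x$.* Given $y$, let $Y_a$ be its mass on group $a$, and let $\mu$ be its mass on unmarked constraints. Then

$$-2\lambda_{\min}(\mathcal A^*y)=\big(\|Y\|_2-k^{-1/2}\big)+\beta\mu .$$

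Both terms are nonnegative, and both vanish at the uniform distribution $y^*$ on the marked constraints. So $\mathrm{val}=0$.

Put $\kappa=2\epsilon\sqrt k\le2\sqrt c$. An $\epsilon$-accurate $y$ has $\mu\le\kappa$ and $\|Y-\mathbf 1/k\|_1^2\le k\|Y\|_2^2-1\le3\kappa$. Hence $\|y-y^*\|_1\le2\kappa+\sqrt{3\kappa}\le0.01$ for small $c$.

Guess $x_a$ to be the heaviest index in group $a$. Each wrong guess contributes at least $1/k$ to $\|y-y^*\|_1$. A solver thus guesses $x_a$ with error probability at most $0.11$, for uniformly random $a$.

*Counting queries.* We use the adversary method [2]. Draw $x$ and $a$ uniformly, and obtain $x'$ by changing $x_a$ to a uniformly random different value. Let $\phi_x$ be the state of the algorithm on input $x$, with all measurements deferred, and put $W=\mathbb E|\langle\phi_x|\phi_{x'}\rangle|$.

Initially $W=1$. At the end, each overlap is at most the sum of the square roots of the two probabilities of guessing coordinate $a$ wrongly. So $W\le2\sqrt{0.11}<0.7$.

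Let $P_{a,i}$ project the query index onto $(a,i)$. The oracles for $x$ and $x'$ differ only at $(a,x_a)$ and $(a,x'_a)$. By symmetry, one query changes $W$ by at most

$$4\beta\,\mathbb E\big[\|P_{a,x_a}\phi_x\|\,\|P_{a,x_a}\phi_{x'}\|\big].$$

Given $x$, the index $(a,x_a)$ is uniform over $k$ values. Given $x'$, it is uniform over $k(g-1)$ values. By Cauchy–Schwarz, the change is at most $4\beta/(k\sqrt{g-1})$. The number of queries is therefore

$$\Omega\big(k\sqrt{g-1}/\beta\big)=\Omega(k\sqrt m)=\Omega(\sqrt m/\epsilon^2).$$

∎
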